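\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[english]{babel}
\usepackage{enumitem}

\numberwithin{equation}{section}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
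\DeclareMathOperator{\dv}{div}

\title[Smooth hypersurfaces and the L\"uroth problem]{Smooth hypersurfaces, their tangent lines and the stable L\"uroth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14E08, 14M20, 14C25, 14J70}
\keywords{Hypersurfaces, unirationality, stable rationality, zero-cycles}

\begin{document}

\begin{abstract}
In every dimension $N\geq 7$ we construct smooth projective hypersurfaces over $\mQ$ which are unirational over $\mQ$ and are not stably rational, nor even retract rational, over $\mC$. Their degree can be any integer between $\log_2N+2$ and $(N+3)/2$, and their equations are explicit.

We also construct smooth unirational hypersurfaces all of whose unirational parametrizations have degree at least $\exp((1/2+o(1))N)$. The proofs combine the geometry of highly tangent lines with a $p$-adic invariant of zero-cycles.
\end{abstract}

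\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The result}

Two of the first counterexamples to the L\"uroth problem were smooth hypersurfaces: the cubic threefolds of Clemens and Griffiths \cite{CG}, and the unirational quartic threefolds of Segre \cite{Seg}, which are irrational by Iskovskikh and Manin \cite{IM}. This paper is about the stable form of that problem. Are there smooth hypersurfaces of arbitrarily large dimension and degree which are unirational but not stably rational?

Each of the two properties has been studied at length. Morin \cite{Mor} proved that a general complex hypersurface of degree $d$ is unirational when its dimension $N$ is large enough. This was extended to all smooth hypersurfaces by Harris, Mazur and Pandharipande \cite{HMP}, with a bound improved by Beheshti and Riedl \cite{BR}. Even the recent bound of Cheng \cite{Che} is doubly exponential in $d$. In the other direction, after work of Voisin \cite{Voi}, Colliot-Th\'el\`ene and Pirutka \cite{CTP} and Totaro \cite{Tot}, Schreieder \cite{Sch19} proved that a very general hypersurface with $N\geq 3$ and $d\geq\log_2N+2$ is not stably rational; see \cite{NO,LS} for improvements.

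The ranges covered by these theorems meet only in small dimension. They do meet for the very general quartic fivefold, by Nicaise and Ottem \cite{NO}, and the very general cubic threefold is a further example, by Engel, de Gaay Fortman and Schreieder \cite{EGS}. To our knowledge no smooth example of large degree was available. We prove the following.

\begin{bigthm}\label{Th:A}
Let $d\geq 5$ and $2d-3\leq N\leq 2^{d-2}+d-4$. There is a smooth hypersurface $X\subset\mP^{N+1}$ of degree $d$, defined and unirational over $\mQ$, such that $X_\mC$ is not retract rational, hence not stably rational.
\end{bigthm}

The choice $d=\lfloor (N+3)/2\rfloor$ gives examples in every dimension $N\geq 7$. For such $N$ the theorem allows every degree from Schreieder's bound $\log_2N+2$ up to $(N+3)/2$. It says nothing in dimension at most six, and the hypersurfaces are special: we do not address the unirationality of a general hypersurface in this range.

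The failure of stable rationality can be measured. For a smooth projective variety $X$ over a subfield of $\mC$, the \emph{torsion order} $\Tor(X)$ is the least positive integer which kills the degree zero part of $\CH_0(X_E)$ for all fields $E\supset\mC$; we set it equal to $0$ if there is none. It equals $1$ if $X_\mC$ is retract rational, and it divides the degree of every dominant rational map $\mP^{\dim X}_\mC\dashrightarrow X_\mC$ (see \cite{CTP,CL}).

\begin{bigthm}\label{Th:B}
Let $N\geq 12$, put $n=\lceil\log_2N\rceil$, and let $n+2\leq d\leq (N-n+4)/2$. There is a smooth hypersurface $X\subset\mP^{N+1}$ of degree $d$ over $\mQ$ with a dominant rational map $\mP^N\dashrightarrow X$, defined over $\mQ$ and of degree at most $(d-1)!$, such that $\Tor(X)$ is divisible by $\lcm(1,2,\ldots,d-n)$.
\end{bigthm}

If $d$ is taken as large as possible, then by the prime number theorem every parametrization of $X$, even over $\mC$, has degree at least $\exp((1/2+o(1))N)$.

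\smallskip

Schreieder \cite{Sch21} proved this divisibility for very general hypersurfaces. In order to combine it with unirationality over $\mQ$, we show that it follows from congruences on the equation. Fix integers $m\geq2$, $n\geq1$, $d\geq n+m$, a prime $p\nmid m$, and a collection $\sI$ of non-empty subsets of $I_0:=\{1,\ldots,n\}$ with $I_0\in\sI$. For $I\subset I_0$ write $t^I=\prod_{i\in I}t_i$, and set
\begin{equation}\label{theta}
e=\Big\lceil\frac{n+1}{m}\Big\rceil,\qquad h=\sum_{I\subset I_0,\ |I|\leq e}t^I,\qquad
\theta=t^{I_0}+(ph)^m+\sum_{I\in\sI}t^Iw_I^m.
\end{equation}
We have $1\leq e\leq n$ and $n<me\leq n+m$, so $\deg\theta\leq d$. Substituting $t_i=b_i/b_0$ and $w_I=z_I/b_0$ we get a form $\Theta=b_0^d\,\theta$ of degree $d$ in the variables $b_0,\ldots,b_n$ and $z_I$, $I\in\sI$.

\begin{bigthm}\label{Th:C}
Let $M=d(m+n^2)+m+1$. Let $F$ be a form of degree $d$ in these variables, with integer coefficients, which is congruent modulo $p^M$ to a unit multiple of $\Theta$. If $X=(F=0)$ is smooth over $\mQ$, then $m$ divides $\Tor(X)$.
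\end{bigthm}

The form $\Theta$ is a variant of those in \cite{Sch19,Sch21}, which in turn generalize an example of Hassett, Pirutka and Tschinkel \cite{HPT}. The use of the symbol $\{t_1,\ldots,t_n\}$ and the relation which makes it vanish (Lemma~\ref{pfister}) are also taken from Schreieder's papers, and for $m=2$ examples over $\mQ$ are already in \cite{Sch19}. Our argument differs in that we do not look for an unramified class on a degenerate variety. We evaluate the symbol on $X$ itself, but only at the points of a bounded $p$-adic region. The choice of $h$ forces the symbol to vanish at the edge of that region, and a reciprocity law then shows that the evaluation respects rational equivalence.

For unirationality we use the classical residual point of a line with contact of order $d-1$, as in \cite{Seg,Che}. We single out a linear system $\sL$ of forms for which the contact conditions are linear in some of the coordinates, so that the tangent lines form a rational variety. Theorems~\ref{Th:A} and~\ref{Th:B} follow because $\sL$ is large enough to contain $\Theta$.

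\smallskip

The construction is explicit. Here is its first case.

\begin{example}
In the coordinates $x_1,\ldots,x_4,y_1,y_2,y_3,u_1,u_2$ of $\mP^8$ put
\begin{align*}
H&=u_1^2+u_1(y_1+y_2+u_2)+y_1y_2+y_1u_2+y_2u_2,\\
\Theta&=y_1y_2u_2(u_1^2+y_3^2)+9u_1H^2+u_1^2(y_1x_1^2+y_2x_2^2+u_2x_3^2)+u_1y_1u_2x_4^2,\\
G_1&=x_1^4y_1+x_2^4y_2+x_3^4y_3+x_4^4u_1+y_1^5+y_2^5+y_3^5+u_1^5+u_2^5,\\
G_2&=x_1u_1^4+\sum_{j=2}^4\big(x_1^{j-1}x_ju_1^{5-j}+y_{j-1}x_1^ju_1^{4-j}\big).
\end{align*}
The quintic sevenfold $14\,\Theta+3^{58}(2G_1+7G_2)=0$ is smooth and unirational over $\mQ$, and it is not stably rational over $\mC$.
\end{example}

\section{The tangent lines}\label{sec:lines}

This section contains the geometry needed for Theorems~\ref{Th:A} and~\ref{Th:B}. Let $d\geq3$ and $N\geq 2d-4$. We divide the coordinates of $\mP^{N+1}$ into three groups:
\[
x=(x_1,\ldots,x_{d-1}),\qquad y=(y_1,\ldots,y_{d-2}),\qquad u=(u_1,\ldots,u_{N+5-2d}).
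\]

\subsection{The linear system}

\begin{defn}\label{defL}
We denote by $\sL$ the $\mZ$-module spanned by the monomials of degree $d$ which satisfy both of the following conditions:
\begin{enumerate}[label=(\roman*)]
\item the total degree in $x$ is at most $d-1$;
\item if the total degree in $x$ is at least $2$, then the total degree in $y$ is at most $1$.
\end{enumerate}
\end{defn}

Write $(v_1,\ldots,v_{N+3-d})=(y,u)$, and note that $N+3-d\geq d-1$. The following forms belong to $\sL$:
\begin{align*}
G_1&=\sum_{i=1}^{d-1}x_i^{d-1}v_i+\sum_{i=1}^{N+3-d}v_i^d,\\
G_2&=x_1u_1^{d-1}+\sum_{j=2}^{d-1}\big(x_1^{j-1}x_ju_1^{d-j}+y_{j-1}x_1^ju_1^{d-1-j}\big).
\end{align*}

\begin{lem}\label{smooth}
If $F\in\sL$ is congruent to a unit multiple of $G_1$ modulo a prime $\ell\nmid d(d-1)$, then $X=(F=0)$ is smooth over $\mQ$.
\end{lem}

\begin{proof}
The form $G_1$ is a sum of forms $x_i^{d-1}v_i+v_i^d$ and $v_j^d$ in disjoint sets of variables. In characteristic $\ell$ the partial derivatives of each summand vanish simultaneously only at the origin. So the reduction of $X$ modulo $\ell$ is smooth, and therefore $X$ is smooth.
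\end{proof}

\subsection{The variety of tangent lines}

Let $F\in\sL$. Let $q=(x,y,u)$ be a point of $\mA^{N+2}$, and let $a$ be a vector with $x$-coordinates $(1,a_2,\ldots,a_{d-1})$ and with all other coordinates zero. We regard $a$ as a point of $\mA^{d-2}$. By condition (i) we can write
\[
F(q+sa)=F(q)+\sum_{j=1}^{d-1}s^jF_j(a,q),
\]
where $F_j$ has degree at most $j$ in $a$ and is homogeneous of degree $d-j$ in $q$.

Only the monomials of degree at least $2$ in $x$ contribute to $F_2,\ldots,F_{d-1}$. By condition (ii), these $d-2$ polynomials have total degree at most one in the $d-2$ variables $y$. Let $\delta(a,x,u)$ be the determinant of the matrix $(\partial F_j/\partial y_i)_{j\geq 2,\,i}$.

\begin{defn}
The \emph{variety of tangent lines} is
\[
V:=\big\{(a,q)\in\mA^{d-2}\times\mA^{N+2}\ \big|\ F_2=\cdots=F_{d-1}=0,\ \ \delta F_1\neq0\big\}.
\]
\end{defn}

By Cramer's rule, forgetting $y$ identifies $V$ over $\mQ$ with an open subset, possibly empty, of the affine space with coordinates $(a,x,u)$. For $(a,q)\in V$ the polynomial $F(q+sa)$ has degree one in $s$. Its root gives a morphism to the affine cone $\widehat X$ over $X=(F=0)$:
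\[
\rho\colon V\To\widehat X,\qquad \rho(a,q)=q-\frac{F(q)}{F_1(a,q)}\,a.
\]

\begin{prop}\label{unirational}
Let $F\in\sL$ be congruent to a unit multiple of $G_2$ modulo a prime $\ell$, and suppose that $X$ is smooth over $\mQ$. Then there is a dominant rational map $\mP^N\dashrightarrow X$, defined over $\mQ$, of degree at most $(d-1)!$.
\end{prop}

\begin{proof}
Consider the point $(a^0,q^0)$ at which $u_1=1$, while $a_2,\ldots,a_{d-1}$ and the other coordinates of $q$ vanish. For the form $G_2$ we have at this point
\[
F=F_2=\cdots=F_{d-1}=0,\qquad F_1=\frac{\partial F}{\partial x_1}=1,
\]
and both $(\partial F_j/\partial a_i)$ and $(\partial F_j/\partial y_{i-1})$, for $2\leq i,j\leq d-1$, are the identity matrix. For the given form, the same holds modulo $\ell$ up to a unit factor.

Since $F$ does not depend on $a$, the Jacobian matrix of $F,F_2,\ldots,F_{d-1}$ with respect to $x_1,a_2,\ldots,a_{d-1}$ is invertible modulo $\ell$ at $(a^0,q^0)$. Hensel's lemma gives a point $(a,q)\in V(\mQ_\ell)$, with $q\in\widehat X$, at which $\det(\partial F_j/\partial a_i)\neq0$. The projection $V\to\mA^{N+2}$ to the $q$-coordinates is \'etale there. Its image therefore contains a dense open subset of the geometrically irreducible cone $\widehat X$. As $\rho(a',q')=q'$ whenever $q'\in\widehat X$, the morphism $\rho$ is dominant.

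For $j\geq1$ we have
\[
F_j(a,q+sa)=\sum_{i\geq j}\binom ij s^{i-j}F_i(a,q).
\]
It follows that $\delta$, $V$ and $\rho$ are invariant under $(a,q)\mapsto(a,q+sa)$. Moreover $V$ is stable under scaling of $q$, and $\rho$ commutes with this scaling. So the slice $V'=V\cap(x_1=0,\ u_1=1)$, which is an open subset of $\mA^N_\mQ$, dominates the affine chart $u_1=1$ of $X$.

The fibre of $V'$ over a general point $q'$ of this chart is finite, and it is in bijection with the set of $a$ such that $(a,q')\in V$. This set is open in the locus $F_2(a,q')=\cdots=F_{d-1}(a,q')=0$, so it consists of isolated points of that locus. By B\'ezout's theorem it has at most $(d-1)!$ elements.
\end{proof}

\section{The $p$-adic invariant}

In this section we keep the notation of Theorem~\ref{Th:C}.

\subsection{Some general results about symbols}

For a field $E$ let $k_j(E)=K_j^{\mathrm M}(E)/m$ denote Milnor $K$-theory modulo $m$. A discrete valuation $v$ has a residue map $\partial_v$, which factors through the completion. We normalize it so that
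\[
\partial_v\{f,c_1,\ldots,c_j\}=v(f)\{\bar c_1,\ldots,\bar c_j\}
\]
when the $c_i$ are units. We shall use the following facts; see \cite[\S\S7.3, 7.4 and 8.1]{GS} and \cite{Kat}.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} Finite field extensions have norm maps $\Nm$. They are transitive and satisfy the projection formula. If $E'/E$ is finite separable, $\widetilde E/E$ is any extension and $E'\otimes_E\widetilde E=\prod E_i$, then $(\Nm_{E'/E}\beta)_{\widetilde E}=\sum\Nm_{E_i/\widetilde E}(\beta_{E_i})$.
\item\label{K2} If $E'/E$ is finite separable and $v$ is a discrete valuation of $E$, then $\partial_v\circ\Nm_{E'/E}=\sum_{v'\mid v}\Nm_{\kappa(v')/\kappa(v)}\circ\,\partial_{v'}$.
\item\label{K3} If $C$ is a smooth projective integral curve over $E$ and $\beta\in k_j(E(C))$, then $\sum_{Q\in C}\Nm_{E(Q)/E}\partial_Q\beta=0$.
\item\label{K4} If $A$ is an excellent regular local ring of dimension two with residue field $\kappa$, then
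\[
k_{j+2}(\operatorname{Frac}A)\To\bigoplus_{\operatorname{ht}\mathfrak p=1}k_{j+1}(\kappa(\mathfrak p))\To k_j(\kappa)
\]
is a complex. On the summand of $\mathfrak p$, the second arrow is the sum of the norms of the residues at the closed points of the normalization of $A/\mathfrak p$.
\end{enumerate}

The next lemma is Schreieder's relation for Fermat--Pfister forms \cite{Sch21}. We include the short proof.

\begin{lem}\label{pfister}
Let $E$ be a field in which $-1$ is an $m$-th power. Let $t_1,\ldots,t_n\in E^*$ and $\alpha=\{t_1,\ldots,t_n\}\in k_n(E)$. Let $c=\sum_{I\subset I_0}t^Iw_I^m$, where the $w_I\in E$ are not all zero. If $c=0$ then $\alpha=0$, and if $c\neq0$ then $\alpha\cdot\{c\}=0$.
\end{lem}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being clear. Write $\alpha=\alpha'\cdot\{t_n\}$ and $c=c'+t_nc''$, where $c'$ and $c''$ are sums of the same kind for $t_1,\ldots,t_{n-1}$. We may assume $\alpha'\neq0$. By induction $c'$ and $c''$ are not both zero, and $\alpha'$ annihilates the class of whichever of them is non-zero.

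If $c''=0$, then $c=c'\neq 0$ and we are done. If $c'=0$, then $c=t_nc''\neq 0$ and we conclude by $\{t_n,t_n\}=\{t_n,-1\}=0$. Otherwise put $r=-t_nc''/c'$, so that $\alpha=\alpha'\cdot\{r\}$ and $c=c'(1-r)$. If $c=0$ then $r=1$ and $\alpha=0$. If $c\neq0$ then $\alpha\cdot\{c\}=\alpha'\cdot\{r,1-r\}=0$.
\end{proof}

Now let $L$ be a complete discretely valued field of characteristic zero, with valuation ring $\sO$, uniformizer $\pi$ and residue field $\kappa$. The specialization map
\[
\sigma\colon k_n(L)\To k_n(\kappa),\qquad\sigma(\beta)=\partial(\{\pi\}\cdot\beta),
\]
sends a symbol of units to the symbol of their reductions. We need a reciprocity law for the open unit disc.

\begin{lem}\label{disc}
Let $\gamma\in k_{n+1}(L(T))$ vanish over the completion of $L(T)$ for the Gauss valuation. Then
\[
\sum_{|T(R)|<1}\sigma\big(\Nm_{L(R)/L}\partial_R\gamma\big)=0,
\]
where $R$ runs over the closed points of $\mA^1_L$ with $|T(R)|<1$.
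\end{lem}

\begin{proof}
Apply \ref{K4} to $A=\sO[T]_{(\pi,T)}$ and to $\{\pi\}\cdot\gamma$. The primes of height one of $A$ are $(\pi)$ and the primes $\mathfrak p_R$ attached to the points $R$ of the statement. The residue at $(\pi)$ vanishes by hypothesis, and the residue at $\mathfrak p_R$ is $-\{\pi\}\cdot\partial_R\gamma$.

The normalization of $A/\mathfrak p_R$ is the valuation ring of $L(R)$. By \ref{K2}, the second arrow of the complex is therefore $\partial\circ\Nm_{L(R)/L}$ on this summand. By the projection formula it sends $-\{\pi\}\cdot\partial_R\gamma$ to $-\sigma(\Nm_{L(R)/L}\partial_R\gamma)$.
\end{proof}

\subsection{The symbol on the hypersurface}

After dividing $F$ by an integer prime to $p$, we can write $F/b_0^d=\theta+p^Mg$, where $g\in\mZ_{(p)}[t,w]$ has degree at most $d$. Let $U\subset X$ be the open subset $b_0b_1\cdots b_n\neq0$. It is affine, and its coordinate ring is generated by the $t_i^{\pm1}$ and the $w_I$. On $U$ we put
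\[
\mu=t_1\cdots t_n,\qquad\varphi=\frac{p^Mg}{\mu},\qquad\alpha=\{t_1,\ldots,t_n\}.
\]
The equation of $U$ becomes
\begin{equation}\label{eqU}
\mu(1+\varphi)+(ph)^m+\sum_{I\in\sI}t^Iw_I^m=0.
\end{equation}
We set $B=m+n^2$, so that $M=dB+m+1$. In the next lemma the valuation is written multiplicatively and may have any rank.

\begin{lem}\label{dichotomy}
Let $E$ be a henselian valued field of characteristic zero in which $|p|<1$ and $-1$ is an $m$-th power. Let $(t,w)\in U(E)$ be a point at which $|\varphi|\leq1$ and $\alpha\neq0$ in $k_n(E)$. Then
\[
|t_i^{\pm1}|\leq|p|^{-B},\qquad|w_I|\leq|p|^{-B},\qquad|\varphi|\leq|p|.
\]
\end{lem}

\begin{proof}
We begin with an observation. Suppose that $\sum_{I\subset I_0}t^Ic_I^m+\varepsilon=0$, where $|\varepsilon|<|t^Jc_J^m|$ for some $J$. Since $|m|=1$, Hensel's lemma gives $t^Jc_J^m+\varepsilon=t^J\tilde c^{\,m}$ for some $\tilde c\in E^*$. Lemma~\ref{pfister} would then give $\alpha=0$. So no such relation exists.

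We apply this to \eqref{eqU}, where $(ph)^m$ is the term of index $\emptyset\notin\sI$ and $\varepsilon=\mu(1+\varphi)$. We get
\begin{equation}\label{terms}
|ph|^m\leq|\mu|,\qquad|t^Iw_I^m|\leq|\mu|\quad(I\in\sI).
\end{equation}
We also apply it to the identity $\sum_{|I|\leq e}t^I-h=0$, with $\varepsilon=-h$. We get $|t^I|\leq|h|$ whenever $|I|\leq e$.

Let $\log$ denote the passage to additive notation in the divisible hull of the value group, with the order preserved. Put $\xi_i=\log|t_i|$, $\xi=\sum\xi_i=\log|\mu|$ and $\lambda=-\log|p|>0$. The inequalities above give
\begin{equation}\label{polytope}
\sum_{i\in I}\xi_i\leq\lambda+\frac{\xi}{m}\qquad(|I|\leq e).
\end{equation}
For $I=\emptyset$ this says $\xi\geq-m\lambda$. Averaging over the sets $I$ with $e$ elements gives $(e/n-1/m)\xi\leq\lambda$. As $me-n\geq1$, we obtain $\xi\leq nm\lambda$. Now \eqref{polytope} for $I=\{i\}$ gives $\xi_i\leq(n+1)\lambda\leq B\lambda$. Consequently
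\[
\xi_i=\xi-\sum_{j\neq i}\xi_j\geq-m\lambda-(n^2-1)\lambda\geq-B\lambda.
\]
By \eqref{terms} we have $m\log|w_I|\leq\sum_{i\notin I}\xi_i\leq n(n+1)\lambda$ when $w_I\neq0$, so $|w_I|\leq|p|^{-B}$.

Finally, $|g|\leq|p|^{-dB}$ and $|\mu|\geq|p|^m$. Hence $|\varphi|\leq|p|^{M-dB-m}=|p|$.
\end{proof}

\subsection{Zero-cycles}

Let $L$ be as in Lemma~\ref{disc}. We suppose from now on that $\kappa$ has characteristic $p$ and that $-1$ is an $m$-th power in $L$.

\begin{defn}
For a closed point $P$ of $X_L$ we set
\[
\Phi(P)=\begin{cases}
\sigma\big(\Nm_{L(P)/L}\alpha(P)\big)&\text{if }P\in U_L\text{ and }|\varphi(P)|<1,\\
0&\text{otherwise.}
\end{cases}
\]
We extend $\Phi$ linearly to zero-cycles.
\end{defn}

\begin{prop}\label{invariant}
The map $\Phi$ induces a homomorphism $\CH_0(X_L)\to k_n(\kappa)$.
\end{prop}

\begin{proof}
Let $\nu\colon C\to X_L$ be the normalization of an integral curve, and let $f\in L(C)^*$. We must show that $\Phi(\nu_*\dv f)=0$. This is clear if $\nu(C)$ misses $U_L$. Otherwise $\varphi$ is an element of $L(C)$ and $\alpha$ is an element of $k_n(L(C))$. We put $\beta=\{f\}\cdot\alpha$ and claim that
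\begin{equation}\label{sum}
\Phi(\nu_*\dv f)=\sum_{|\varphi(Q)|<1}\sigma\big(\Nm_{L(Q)/L}\partial_Q\beta\big),
\end{equation}
where $Q$ runs over all closed points of $C$ at which $\varphi$ is regular and $|\varphi(Q)|<1$.

If $\nu(Q)\in U_L$, then $\partial_Q\beta=\ord_Q(f)\,\alpha(Q)$. By \ref{K1} these points contribute exactly the left-hand side of \eqref{sum}.

Let $Q$ be a point in the sum with $\nu(Q)\notin U_L$. One of the functions $t_i^{\pm1}$, $w_I$ has a pole at $Q$. The completion of $L(C)$ at $Q$ is a field of Laurent series over $L(Q)$. We give it the valuation of rank two obtained by composing $\ord_Q$ with the valuation of $L(Q)$; this valuation is henselian because both of its constituents are. For it we have $|\varphi|<1$, while a function with a pole is larger than every power of $|p|^{-1}$. By Lemma~\ref{dichotomy} the class $\alpha$ vanishes over this completion. Hence $\partial_Q\beta=0$, and \eqref{sum} is proved.

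Suppose first that $\varphi$ is algebraic over $L$. Then $|\varphi(Q)|$ does not depend on $Q$. The sum in \eqref{sum} is either empty or runs over the whole of $C$, and in the second case it vanishes by \ref{K3}.

Suppose now that $\varphi$ is transcendental over $L$. We regard $L(C)$ as a finite extension of $L(T)$ by setting $T=\varphi$, and we put $\gamma=\Nm_{L(C)/L(T)}\beta$. By \ref{K2} the sum in \eqref{sum} equals the sum in Lemma~\ref{disc}. Let $E$ be the completion of $L(T)$ for the Gauss valuation, and write $L(C)\otimes_{L(T)}E=\prod E_i$. Each $E_i$ is complete and satisfies $|\varphi|=1$. By Lemma~\ref{dichotomy} the class $\alpha$, and with it $\beta$, vanishes over every $E_i$. So $\gamma_E=0$ by \ref{K1}, and Lemma~\ref{disc} finishes the proof.
\end{proof}

\subsection{The torsion order - Proof of Theorem~\ref{Th:C}}

\begin{proof}[Proof of Theorem~\ref{Th:C}]
Put $r=\Tor(X)$. We may assume $r>0$. Choose a point $P_0\in X(\overline\mQ)$ with $b_0=0$. Applying the definition of $r$ to the generic point of $X_\mC$, we get a decomposition of the diagonal as in \cite{BS}:
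\[
r\,\Delta_X=r\,(X\times P_0)+Z\quad\text{in }\CH_{\dim X}(X_\mC\times X_\mC),
\]
where $Z$ is supported on $D\times X$ for a proper closed subset $D\subset X_\mC$. By spreading out and specializing, such a relation holds over $\overline\mQ$, and hence over a number field $K$. We may assume that $P_0$ is $K$-rational and that $-1$ is an $m$-th power in $K$. Since zero-cycles on a smooth variety can be moved off $D$, the action of correspondences shows that $r$ kills the degree zero part of $\CH_0(X_L)$ for every field $L\supset K$.

Choose a place of $K$ above $p$, with residue field $\mF$. Let $L$ be the completion of $K(\tau_1,\ldots,\tau_n)$ for the corresponding Gauss valuation. Its residue field is $\kappa=\mF(\tau_1,\ldots,\tau_n)$. In \eqref{eqU} we put $t_i=\tau_i$, and $w_I=0$ for $I\neq I_0$. The resulting polynomial in $w=w_{I_0}$ has coefficients in $\sO$, and its reduction is
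\[
\tau_1\cdots\tau_n\,(1+w^m).
\]
This has a simple root in $\kappa$. By Hensel's lemma we obtain a point $P_1\in U(L)$ with integral coordinates and with $|\varphi(P_1)|\leq|p|^M<1$. As $P_0\notin U$, we have
\[
\Phi(P_1-P_0)=\{\tau_1,\ldots,\tau_n\}\in k_n(\kappa).
\]
The successive residues along $\tau_1=0,\ldots,\tau_n=0$ send this symbol to $1\in\mZ/m$, so it has order $m$. It is killed by $r$, by Proposition~\ref{invariant}. Therefore $m$ divides $r$.
\end{proof}

\section{Proof of Theorem~\ref{Th:A}}

We take $m=2$, $n=d-2\geq3$ and $p=3$. The hypothesis on $N$ is equivalent to
\[
n+2\leq N-n+1\leq2^n-1.
\]
So we can choose a collection $\sI$ of $N-n+1$ non-empty subsets of $I_0$ which contains the $n+2$ distinct sets
\[
\{1\},\ \ldots,\ \{n\},\quad\{1,n\},\quad I_0.
\]
The corresponding form $\Theta$ has $N+2$ variables. We divide them as in Section~\ref{sec:lines} by setting
\[
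x=(z_{\{1\}},\ldots,z_{\{n\}},z_{\{1,n\}}),\qquad y=(b_1,\ldots,b_{n-1},z_{I_0}),
\]
and by taking for $u$ the remaining ones. The first two groups have $d-1$ and $d-2$ elements, as required.

The only monomials of $\Theta$ which involve $x$ are $b_0^{d-2-|I|}z_I^2\prod_{i\in I}b_i$, for $I=\{1\},\ldots,\{n\},\{1,n\}$. They have degree $2\leq d-1$ in $x$ and degree at most one in $y$. Thus $\Theta\in\sL$.

Let $\ell_1$ and $\ell_2$ be distinct primes different from $3$, with $\ell_1\nmid d(d-1)$. We put
\[
F=\ell_1\ell_2\,\Theta+3^M(\ell_2G_1+\ell_1G_2)\in\sL.
\]
Modulo $\ell_1$, $\ell_2$ and $3^M$ this form is a unit multiple of $G_1$, $G_2$ and $\Theta$ respectively. The hypersurface $X=(F=0)$ is smooth by Lemma~\ref{smooth}, and it is unirational over $\mQ$ by Proposition~\ref{unirational}. By Theorem~\ref{Th:C} its torsion order is even, so $X_\mC$ is not retract rational.\qed

\begin{rmk}
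The example in the introduction is the case $d=5$, $N=7$, $\ell_1=7$, $\ell_2=2$, with $u=(b_0,b_3)$. In general the proof applies to every form in $F+3^M\ell_1\ell_2\sL$. The hypersurfaces with the properties of Theorem~\ref{Th:A} are therefore Zariski dense in the linear system.
\end{rmk}

\section{Proof of Theorem~\ref{Th:B}}

Here $n=\lceil\log_2N\rceil\geq4$. We treat all the integers $m$ with $2\leq m\leq d-n$ at once, using a different prime for each. There are two steps.

\begin{enumerate}[label=(\arabic*)]
\item The hypotheses give $2d-3\leq N-n+1\leq2^n-1$. We choose a collection $\sI$ of $N-n+1$ non-empty subsets of $I_0$ with $I_0\in\sI$. Among the variables $z_I$ we choose two disjoint groups $x$ and $y$, of $d-1$ and $d-2$ elements, and we take for $u$ all the remaining coordinates.

For each $m$ we choose a prime $p_m>d$, these primes being distinct. Let $\Theta_m$ and $M_m$ be the form and the exponent of Theorem~\ref{Th:C} for the data $m,n,d,p_m,\sI$. A monomial of $\Theta_m$ involves at most one variable $z_I$, and then with exponent $m\leq d-1$. So $\Theta_m\in\sL$.

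\item Choose two further distinct primes $\ell_1,\ell_2>d$. By the Chinese remainder theorem there is a form $F\in\sL$ such that
\[
F\equiv G_1\bmod\ell_1,\qquad F\equiv G_2\bmod\ell_2,\qquad F\equiv\Theta_m\bmod p_m^{M_m}
\]
for all $m$. By Lemma~\ref{smooth} the hypersurface $X=(F=0)$ is smooth. Proposition~\ref{unirational} provides the parametrization over $\mQ$ of degree at most $(d-1)!$. By Theorem~\ref{Th:C} every integer $m\leq d-n$ with $m\geq 2$ divides $\Tor(X)$, and hence so does $\lcm(1,\ldots,d-n)$.\qed
\end{enumerate}

\end{document}
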